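\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fU}{\mathfrak U}
\newcommand{\sq}{\mathsf q}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\crk}{cr}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
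\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Sylvester's conjecture over real quadratic fields]{The $4,7$ cases of Sylvester's conjecture over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the $4,7$ cases of Sylvester's conjecture to real quadratic fields $F=\Q(\sqrt d)$, in which $3$ may be inert, ramified or split. If the class number of $\Q(\sqrt{-3d})$ is prime to $3$, then every split prime element of absolute norm $4$ or $7$ modulo $9$ has an associate which is a sum of two cubes in $F$, and so has its square. For $d\equiv6\bmod 9$ all the associates are such sums. We deduce this from a rank one $3$-converse theorem for $X^3+Y^3=\alpha$, which holds over every real quadratic field and allows $\alpha$ to have arbitrarily many prime factors. The proof identifies the descent classes of certain CM points with elliptic units, and then applies Kolyvagin's method in a tame family with two variables.
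\end{abstract}

\maketitle

\section{Introduction}

Call an element of a field a \emph{cube sum} if it is a sum of two cubes in that field. Sylvester's conjecture says that the primes $p\equiv4,7,8\bmod 9$ and their squares are cube sums in $\Q$. For $p\equiv4,7\bmod 9$ a proof was announced by Elkies \cite{El}. Dasgupta and Voight \cite{DV} treated those $p$ modulo which $3$ is not a cube, and Yin \cite{Yin} treated all of them. Burungale and Tian \cite{BT1} then settled $p\equiv8\bmod9$. More recently OpenAI \cite{OA} has announced that Selmer corank one implies rank one for every elliptic curve over $\Q$ and every prime; see also \cite{BT2}. These results concern curves defined over $\Q$.

Yin's theorem can be read as a statement about the algebra $\Q\times\Q$: the prime element $(p,1)$ and its square are cube sums. We prove the corresponding statement for the real quadratic fields $F=\Q(\sqrt d)$, where $d>1$ is squarefree.

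\begin{theorem}\label{main1}
Suppose that $3$ does not divide the class number of $\Q(\sqrt{-3d})$. Let $\pi\in\CO_F$ have norm $\pm p$, where $p\nmid d$ is a prime and $p\equiv4,7\bmod9$. Then each of $\pi$ and $\pi^2$ has an associate which is a cube sum in $F$. If $d\equiv6\bmod9$, all associates of $\pi$ and of $\pi^2$ are cube sums in $F$.
\end{theorem}

Behind this is a theorem with no hypothesis on $F$ and no bound on the number of prime factors. Call $\alpha\in F^\times$ \emph{admissible} if it is prime to $3$ and $(\alpha)=\fa\fb^3$, where
\begin{itemize}
\item $\fa$ is a cube-free integral ideal, coprime to its conjugate;
\item $n=\Nm\fa$ is a product of primes $\equiv1\bmod3$, and $n\equiv4,7\bmod9$.
\end{itemize}
The curve $E_\alpha:y^2+\alpha y=x^3$ is $3$-isogenous to $X^3+Y^3=\alpha$. Let $\crk(\alpha)$ be the $\Z_3$-corank of $\Sel_{3^\infty}(E_\alpha/F)$.

\begin{theorem}\label{main2}
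Let $F$ be any real quadratic field and let $\alpha\in F^\times$ be admissible. If $\crk(\alpha)=1$, then
\[\operatorname{rank}E_\alpha(F)=\operatorname{ord}_{s=1}L(E_\alpha/F,s)=1.\]
In particular $\alpha$ is a cube sum in $F$, and the $3$-primary part of the Tate--Shafarevich group of $E_\alpha/F$ is finite.
\end{theorem}

The parity of $\crk(\alpha)$ is given by a congruence. Say that $\alpha$ is \emph{rational at $3$} if it lies in $\Q_3^\times\cdot(F\otimes\Q_3)^{\times3}$. Call an admissible $\alpha$ \emph{odd} in the following cases.
\begin{center}
\begin{tabular}{l|l|l}
 & $n\equiv4\bmod9$ & $n\equiv7\bmod9$\\ \hline
$d\equiv1\bmod3$ & not rational at $3$ & not rational at $3$\\
$d\equiv2\bmod3$ & not rational at $3$ & rational at $3$\\
$d\equiv3\bmod9$ & always & not rational at $3$\\
$d\equiv6\bmod9$ & always & always
\end{tabular}
\end{center}
These are exactly the cases in which $\crk(\alpha)$ is odd, and in Theorem \ref{main1} every odd associate is a cube sum. For composite $\alpha$, or for arbitrary class number, we get a criterion involving only local solubility.

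\begin{corollary}\label{main3}
Let $\alpha$ be admissible and odd. Suppose that the cubic $uX^3+u^2Y^3+\alpha Z^3=0$, with $u\in F^\times$, has points over all completions of $F$ only when $u$ is a power of $\alpha$ times a cube. Then $\alpha$ is a cube sum in $F$.
\end{corollary}

One expects Theorem \ref{main2} for every $\alpha\in F^\times$, and we do not prove this. In particular we do not treat prime factors of norm $2$ modulo $3$, which in general lead to compact Shimura curves, where there are no modular units.

We now describe the construction. Put $K=\Q(\sqrt{-3})$ and $k=\Q(\sqrt{-3d})$, and choose $\beta\in K$ of norm $n$. As in the work of Elkies and Yin, there is a modular parametrization $\varphi$ of $E_\beta$ over $K$. The field $FK(\sqrt[3]{\alpha/\beta})$ is abelian over $k$, so points with complex multiplication by $k$ can be twisted from $E_\beta$ to $E_\alpha$. We show that $y\circ\varphi$ is an eta quotient times the cube of a congruence modular function. The descent classes of our CM points are therefore elliptic units of $k$.

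This alone does not suffice, because these classes are trivial when $\alpha$ has many prime factors or the class group of $k$ is large. So we put the CM points and their Kolyvagin derivatives in a family over a power series ring in two variables. If $\crk(\alpha)=1$ and the CM point is torsion, the whole family has a common divisor. Modulo $\sqrt{-3}$, the elliptic units allow no common divisor except Euler factors at the primes dividing $n$. With two variables these Euler factors are pairwise coprime, and we can exclude them one at a time.

Several ideas come from earlier work. The transformation law in Section 3, and the use of the unbounded denominators theorem \cite{CDT} for cubic roots of modular functions, are taken from Yin \cite{Yin}. He compares $\varphi$ with its conjugate, while we compare it with an eta quotient. For the Manin constant see also \cite{CLN}. Deforming along ring class characters ramified at auxiliary primes is an idea of \cite{OA}, explained in \cite{BT2}; we use no result of those papers. The limit over auxiliary primes follows Sweeting \cite{Sw}. Heegner points and elliptic units were compared at Eisenstein primes by Kriz and Li \cite{KL} and by Castella, Grossi, Lee and Skinner \cite{CGLS}. They use $p$-adic $L$-functions and need $p$ to split in $k$, which we do not. The passage from Kolyvagin classes to a converse theorem is as in W.~Zhang \cite{Zh}. Our Selmer group arguments follow Mazur and Rubin \cite{MR}, and the treatment of the Euler factors is modelled on Jetchev's treatment of Tamagawa numbers \cite{Je}.

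Section 2 contains the descent and reduces everything to Theorem \ref{main2}. Sections 3 and 4 study $\varphi$ and the cubic root of $y\circ\varphi$. The CM points are constructed in Section 5 and their Kolyvagin classes in Section 6. Section 7 compares them with elliptic units, Section 8 completes the proof, and Section 9 gives examples.

\section{Preliminary}

Number fields are taken inside $\mathbb C$, and a bar denotes complex conjugation. Put $\omega=e^{2\pi i/3}$, $\CO=\Z[\omega]$, $\CO_3=\Z_3[\omega]$, $\lambda=\sqrt{-3}$ and $L=FK=kK$. We write $H^\times/3$ for $H^\times/H^{\times3}$. On $E_a:y^2+ay=x^3$ we let $[\omega](x,y)=(\omega x,y)$. Over a field $H$ containing $\omega$ and $a$, the Kummer map of $[\lambda]$ is
\[\delta:E_a(H)\longrightarrow H^\times/3,\qquad (x,y)\longmapsto y.\]

Fix an admissible $\alpha$ and put $E=E_\alpha$. For a prime $v\mid3$ of $L$ let $W_v=\delta(E(L_v))$. The equation $y(y+\alpha)=x^3$ shows that $W_v$ consists of classes of units. By Tate duality it is its own annihilator for the Hilbert symbol. Let $\Sel^+\subset F^\times/3$ and $\Sel^-\subset L^\times/3$ be the eigenspaces of complex conjugation on the $\lambda$-Selmer group of $E/L$.

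\begin{proposition}\label{parity}
The number $\crk(\alpha)$ is odd if and only if $\alpha$ is odd. In that case $\dim\Sel^+=\dim\Sel^-$ and $\crk(\alpha)\le2\dim\Sel^+-1$.
\end{proposition}

\begin{proof}
The groups $\Sel^\pm$ are the Selmer groups of the two $3$-isogenies over $F$ between $E$ and $X^3+Y^3=\alpha$, whose kernels are $\mu_3$ and $\Z/3\Z$. By the Cassels--Tate pairing, $\dim\Sel^++\dim\Sel^--1-\crk(\alpha)$ is even and nonnegative. The local condition $W_v^+=\delta(E(F_v))$ for $\Sel^+$ consists of the $u$ for which
\begin{equation}\label{torsor}
uX^3+u^2Y^3+\alpha Z^3=0
\end{equation}
has a point over $F_v$. For $v\mid\fa$ we have $\omega\in F_v$ and $W_v^+=\langle\alpha\rangle$. So Cassels' formula \cite{Ca} reads
\[\dim\Sel^+-\dim\Sel^-=w-1,\qquad w=\sum_{v\mid3}\bigl(\dim W_v^+-\dim\mu_3(F_v)\bigr).\]
We show that $w=1$ if $\alpha$ is odd, and $w=2$ otherwise.

Suppose $3\nmid d$. Modulo local cubes write $\alpha=1+3(r-1)$ and $u=1+3t$, with $r\in\CO_F/3$ and $t$ in the residue field at $v$. Then $\alpha$ is rational at $3$ if and only if $r\in\F_3$. Also $\Tr r=0$ or $1$ according as $n\equiv4$ or $7$. It is enough to solve \eqref{torsor} modulo $9$, and there we may assume $X+Y+Z=0$. With $D=X-Y$ the equation becomes $tD^3+rZ^3-ZD^2\equiv0\bmod3$. Thus $W_v^+$ is the image of $Z\mapsto Z-rZ^3$ on the residue field, and
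\[w=2-\#\{v\mid3: r\text{ is a nonzero square modulo }v\}.\]
If $3$ splits, then $r$ is one of $(0,0),(2,2)$, giving $w=2$, or one of $(1,2)$, $(2,1)$, $(0,1)$, $(1,0)$, giving $w=1$. If $3$ is inert, the nonzero squares of $\F_9=\F_3(i)$ are $\pm1,\pm i$. Here $r\in\{0,\pm i\}$ for $n\equiv4$ and $r\in\{-1,-1\pm i\}$ for $n\equiv7$. This agrees with the table.

Suppose $d\equiv3\bmod9$, so that $F_v=\Q_3(\sqrt3)$. Put $U^i=1+(\sqrt3)^i\CO_{F_v}$. The cubes of units form $\pm U^3$, and we may assume $\alpha\in U^1$. A point with $y\notin U^1$ has $\delta\in\langle\alpha\rangle$, because one of $y$, $y+\alpha$, $1/y$ is then divisible by $3\sqrt3$. If $y\in U^1$, put $Y=y+\alpha/2\in(\sqrt3)$. The condition for a point is $\alpha^2/4-Y^2\in U^3$. If $3\mid Y$, it means $\alpha\in7U^3$, and then $y\in U^2=\langle\alpha\rangle U^3$. If $3\nmid Y$, it means $\alpha\in4U^3$, and then $y\notin U^2$. So $w=2$ if $\alpha\in4U^3$, and $w=1$ otherwise.

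If $d\equiv6\bmod9$, then $F_v=\Q_3(\omega)$. So $W_v^+$ is maximal isotropic in a space of dimension $4$, and $w=1$.
\end{proof}

\begin{proof}[Theorem \ref{main2} implies Theorem \ref{main1} and Corollary \ref{main3}]
In the corollary $\dim\Sel^+=1$, so $\crk(\alpha)=1$.

For Theorem \ref{main1}, let $\alpha$ be an odd associate of $\pi$ or $\pi^2$. The minus part of the $3$-class group of $L$ is that of $k$, so it is trivial. Hence the classes in $(L^\times/3)^-$ whose valuations outside $\pi$ are divisible by $3$ form a plane. This plane contains $\Sel^-$ and $\omega$. As $p\not\equiv1\bmod9$, the class of $\omega$ fails the local condition above $\pi$. So $\dim\Sel^-\le1$ and $\crk(\alpha)=1$.

It remains to find an odd associate when $d\not\equiv6\bmod9$. The local units at $3$ then have nine classes modulo cubes, three of them rational. If the fundamental unit $\epsilon$ were rational at $3$, it would be a local cube, since its norm is $\pm1$. Then $L(\sqrt[3]\epsilon)$ would contain an unramified cyclic cubic extension of $k$, which is impossible. So exactly one of $\pi^i,\epsilon\pi^i,\epsilon^2\pi^i$ is rational at $3$, and at least one is odd.
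\end{proof}

From now on $\crk(\alpha)=1$, so $\alpha$ is odd. Let $M$ be the product of the primes $p\mid n$. They split completely in $L$. For each one choose $\varpi\equiv1\bmod3$ in $\CO$ of norm $p$. Let $\fP$ be the prime of $L$ dividing both $\fa$ and $\varpi$, and let $\fp$ be the prime of $k$ below $\fP$. Put
\[\beta=\prod_{p\mid M}\varpi^{\operatorname{ord}_pn},\qquad \xi(a)=\Bigl(\frac a\beta\Bigr)_3\quad\text{for }a\in(\Z/M\Z)^\times.\]
Then $\beta\equiv7$ or $4\bmod\lambda^3$ according as $n\equiv4$ or $7\bmod9$. The norm of $\alpha/\beta$ to $k$ is a cube, so $L(\sqrt[3]{\alpha/\beta})$ is abelian over $k$. Let $\nu$ be the cubic character of $G_k$ with $\sigma\sqrt[3]{\alpha/\beta}=\nu(\sigma)\sqrt[3]{\alpha/\beta}$ for $\sigma\in G_L$. For an idele $t$ of $k$ let $\sigma_t$ be the inverse of its Artin symbol, so that $\sigma_t\zeta=\zeta^{\Nm t}$ for $t\in\widehat\CO_k^\times$ and roots of unity $\zeta$. Write $\nu(t)=\nu(\sigma_t)$.

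Let $\mathcal X$ be the group of cubic characters of $\CO_{k,3}^\times/\Z_3^\times$ which, if $3\nmid d$, are trivial on $1+3\CO_{k,3}$. It has order $3$.

\begin{lemma}\label{character}
The character $\nu$ is unramified outside $3\prod\bar\fp$, and $\nu(t)=\xi(t)^{-1}$ on $\prod\CO_{k,\bar\fp}^\times$. Its restriction $\nu_3$ to $\CO_{k,3}^\times$ lies in $\mathcal X$. If $d\not\equiv6\bmod9$, then $\nu_3=1$ if and only if $\alpha$ is rational at $3$.
\end{lemma}

\begin{proof}
Let $e=\operatorname{ord}_pn$. Modulo $3$, the valuation of $\alpha/\beta$ is $0$ at $\fP$, and $-e$ at the prime of $L$ above $\varpi$ and $\bar\fp$. On inertia at the latter prime, $\sigma_t\sqrt[3]p/\sqrt[3]p\equiv t^{(p-1)/3}\bmod\varpi$. This proves the first assertion.

For $t\in\CO_{k,3}^\times$, the value $\nu(t)$ is trivial exactly when the Hilbert symbol $(t,\alpha/\beta)$ of $L\otimes\Q_3$ is. For $t\in\Z_3^\times$ this is the symbol $(t,\Nm_{L/K}(\alpha/\beta))$ of $\Q_3(\omega)$. It is trivial because both entries are $\pm1$ modulo $3$. If $3$ splits in $F$, the same reason applies to $t\in1+3\CO_{k,3}$. If $3$ is inert in $F$, then $1+3\CO_{k,3}\subset\Z_3^\times\CO_{k,3}^{\times3}$. So $\nu_3\in\mathcal X$.

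Finally, let $\beta_0\in\{4,7\}$ be congruent to $\beta$ modulo $\lambda^3$. Then $L(\sqrt[3]{\beta/\beta_0})/L$ is unramified above $3$. So $\nu_3=1$ if and only if $L(\sqrt[3]{\alpha/\beta_0})/L$ is unramified above $3$. When $\omega\notin F_v$ this means that $\alpha/\beta_0$ is a cube in $F_v$, since unramified extensions of $F_v(\omega)$ are abelian over $F_v$. Taking norms shows that $\beta_0$ is the only rational class that $\alpha$ can have.
\end{proof}

\section{Modular curves and the modular parametrization}

Put $N_0=M$ if $n\equiv4\bmod9$ and $N_0=3M$ if $n\equiv7\bmod9$, and let $N=9N_0$. By cubic reciprocity, the theta series of the Hecke character of $E_{\bar\beta}$ is
\[f(z)=\sum_{m\ge1}a_m\sq^m=\sum_{a\in\CO,\ a\equiv1\ (3)}\overline{\Bigl(\frac a{\bar\beta}\Bigr)}_3\,a\,\sq^{a\bar a},\qquad \sq=e^{2\pi iz}.\]
Since $(\omega/\bar\beta)_3=\omega^{(n-1)/3}$, that character has conductor $\lambda\bar\beta$ or $3\bar\beta$ in the two cases. So $f$ is a newform of weight $2$, level $N$ and character $\xi$.

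We use the model of $X_1(N)$ over $\Q$ in which $\infty$ is rational. By Shimura \cite{Sh71} and Gonz\'alez--Lario \cite{GL} (see \cite[\S2]{Yin}), there is a nonconstant morphism over $K$
\[\varphi:X_1(N)\longrightarrow E_\beta,\qquad\varphi(\infty)=O,\qquad\varphi^*\frac{dx}{2y+\beta}=c_\varphi f\,\frac{d\sq}\sq.\]
We choose it not divisible by $\lambda$. The equation of $E_\beta$ is minimal, so the N\'eron mapping property gives
\begin{equation}\label{integral}
(x/y)\circ\varphi\in\sq\,\CO[[\sq]]\quad\text{and}\quad c_\varphi\in\CO;
\end{equation}
see \cite[(1.6)]{St} and \cite[\S7]{Yin}.

From now on we use the variable $\tau=3z$. Let $\fU\subset\GL_2(\widehat\Z)$ be the group of matrices with lower left entry divisible by $N_0$ and determinant $\equiv1\bmod3$. Its $3$-component has a unique cubic character $\rho_3$ which, on matrices with diagonal entries $\equiv1\bmod3$, is given by
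\begin{equation}\label{rho}
\rho_3\begin{pmatrix}*&b\\3b'&*\end{pmatrix}=\begin{cases}\omega^b,&n\equiv4\bmod9,\\ \omega^{b-b'},&n\equiv7\bmod9.\end{cases}
\end{equation}
In the first case it factors through $\SL_2(\F_3)$. In both cases conjugation by $\sm100{-1}$ inverts it. For $g\in\fU$ with upper left entry $a$, put $\rho(g)=\rho_3(g)\xi(a)^{-1}$.

\begin{proposition}\label{transform}
There is an integer $e_0\ge1$ such that $\fU$ fixes the modular function $y\circ(e_0\varphi)$ and acts on $x\circ(e_0\varphi)$ through $\rho$.
\end{proposition}

\begin{proof}
We follow \cite[\S3]{Yin}. In the variable $\tau$, the group $\Gamma_0(N)$ becomes $\Gamma_0(3N_0)\cap\Gamma^0(3)$, and it acts on $f\,dz$ through $\rho$. Together with $\sm1101$ and $\sm10{N_0}1$ it generates $\Gamma_0(N_0)$. As $a_m=0$ unless $m\equiv1\bmod3$, the first matrix multiplies both $f$ and its conjugate newform by $\omega$. The Fricke involution exchanges these forms up to scalars, and conjugates the first matrix to the inverse of the second. So the second acts by $\omega^{-1}$. Hence
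\[\varphi(g\tau)=[\rho(g)]\varphi(\tau)+\varphi(g\infty)\qquad(g\in\Gamma_0(N_0)).\]
By the Manin--Drinfeld theorem some $e_0$ kills every $\varphi(g\infty)$. The matrices $\sm100t\in\fU$ act trivially, because the Fourier coefficients lie in $K$.
\end{proof}

\section{Cubic root of the descent function}

\begin{lemma}\label{udc}
Let $h$ be a modular function for a subgroup of finite index in $\SL_2(\Z)$. If its Fourier coefficients lie in $\CO$ and its poles in the upper half plane have algebraic $j$-invariants, then $h$ is invariant under a congruence subgroup.
\end{lemma}

\begin{proof}
Calegari, Dimitrov and Tang \cite{CDT} proved that a holomorphic modular form of integral weight for a subgroup of finite index, with Fourier coefficients in $\Z$, is modular for a congruence subgroup. Put $h^c(\tau)=\overline{h(-\bar\tau)}$. Apply their theorem to $h+h^c$ and $(h-h^c)/\lambda$, after removing the poles with an integral polynomial in $j$ and a power of $\eta^{24}$.
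\end{proof}

Define
\[u(\tau)=\prod_{e\mid M}\eta(e\tau)^{\mu(e)}\quad\text{or}\quad u(\tau)=\prod_{e\mid M}\bigl(\eta(e\tau)\eta(3e\tau)\bigr)^{\mu(e)}\]
according as $n\equiv4$ or $7\bmod9$. Since $M>1$ and its prime factors are $\equiv1\bmod3$, the function $U=u^8$ is a modular unit on $X_0(N_0)$ defined over $\Q$.

\begin{theorem}\label{cubic}
After replacing $\varphi$ by $-\varphi$ if necessary, $U\cdot(y\circ\varphi)$ is the cube of a congruence modular function with Fourier coefficients in $K$.
\end{theorem}

\begin{proof}
Put $b=-\beta/2$ and $Y=y-b$, so that $Y^2=x^3+b^2$. Put $t=-x/Y$ and $w=-1/Y$. Then $t$ is a parameter for the formal group of $E_\beta$ over $\CO_3$, and
\begin{equation}\label{formal}
w-b^2w^3=t^3,\qquad y=-t^{-3}(1-bw)^2(1+bw),\qquad\frac{dx}{2Y}=\frac{dt}{1-3b^2w^2}.
\end{equation}
As $w$ is a series in $t^3$, the formal logarithm lies in $t+3t^2\CO_3[[t]]$. It therefore identifies the points with $t\in\sq\CO_3[[\sq]]$ with the $\CO$-module $\sq\CO_3[[\sq]]$. The logarithm of $\varphi$ is $c_\varphi\sum a_m\sq^m/m$.

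We first show that $\lambda\nmid c_\varphi$. Otherwise consider $\varphi'=[\lambda]^{-1}\varphi$ on the upper half plane, with $\varphi'(\infty)=O$. The expansions of $x/y$ and $1/y$ at $\varphi'$ have coefficients in $\CO_3$, by what we just said. They have coefficients in $\CO[1/3]$ by \eqref{integral}, since $[\lambda]$ is invertible on the formal group over that ring. By Lemma \ref{udc}, the stabilizer of $\varphi'$ in $\Gamma_1(N)$ is a congruence subgroup. It contains every parabolic element of $\Gamma_1(N)$, so by Wohlfahrt's theorem \cite{Wo} it contains $\Gamma(N)$, and hence equals $\Gamma_1(N)$. This contradicts the choice of $\varphi$. We choose the sign so that $c_\varphi\equiv1\bmod\lambda$.

Next we compute $\delta(\varphi)$ over the fraction field of $\CO_3[[\sq]]$. It depends only on the logarithm modulo $\lambda$, hence only on $t$ modulo $\lambda$. Modulo $\lambda$, the coefficient $a_m$ counts the ideals of norm $m$ prime to $3\bar\beta$. So we may replace $t\circ\varphi$ by
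\[t_0=\sum_{e\mid M}\mu(e)\sum_{3\nmid m}\Bigl(\sum_{a\mid m}a\Bigr)\sq^{em}.\]
By \eqref{formal}, $\delta(\varphi)$ is the class of $(1+bw)/(1-bw)$. All elements of $1+\lambda^3\sq\CO_3[[\sq]]$ are cubes, so we may compute modulo $\lambda^3$. There $b\equiv1-3r$, where $r=0$ if $n\equiv4$ and $r=1$ if $n\equiv7$. Put $v=t_0+t_0^3+t_0^9+\cdots$. Then $t_0^3\equiv(v-v^3)^3\bmod9$, and the first equation of \eqref{formal} gives
\[bw\equiv v^3+3A,\qquad A=v^7-v^5-r(v^3-v^9).\]
Consequently
\begin{equation}\label{left}
\frac{1+bw}{1-bw}\Bigl(\frac{1-v}{1+v}\Bigr)^3\equiv1+6\,\frac{A-v+v^5}{1-v^6}\equiv1+3(v+rv^3)\pmod{\lambda^3}.
\end{equation}
On the other hand
\[\prod_{m\ge1}\frac{1-\sq^{3m}}{(1-\sq^m)^3}=\exp\Bigl(3\sum_{m\ge1}\sum_{3\nmid a}\frac{\sq^{am}}a\Bigr)\equiv1+3\sum_{m\ge1}\sum_{3\nmid a}a\,\sq^{am}\pmod9.\]
So, up to cubes and a power of $\sq$, the product $\prod\eta(e\tau)^{\mu(e)}$ is $1+3v$ and $\prod\eta(3e\tau)^{\mu(e)}$ is $1+3v^3$.

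Now let $h$ be a cubic root of $((x^3/y^2)\circ\varphi)/u$ with leading coefficient $1$. Comparison with \eqref{left} shows that its coefficients lie in $\CO_3$. They lie in $\CO[1/3]$ by \eqref{integral} and the binomial series. The divisor of $y$ is divisible by $3$, so $h$ is a modular function for a subgroup of finite index. By Lemma \ref{udc} it is a congruence modular function, and $U\cdot(y\circ\varphi)$ is the cube of $hu^3\cdot((y/x)\circ\varphi)$.
\end{proof}

Fix an integer $N'$ divisible by $N$, by the conductor of $\nu$ and by the level of this cubic root. On the open modular curve of level $N'$ over $\Q(\zeta_{N'})$, the pullback of $[\lambda]$ and the covering defined by $\sqrt[3]{1/U}$ are \'etale $\mu_3$-torsors which agree generically. So they agree everywhere, and
\begin{equation}\label{kummer}
\delta(\varphi(\tau))=U(\tau)^{-1}\quad\text{in }H^\times/3
\end{equation}
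whenever $\tau$ gives an $H$-point of that curve. We now multiply $\varphi$ by an integer $\equiv1\bmod3$ so that $e_0$ can be taken to be a power of $3$. This does not affect \eqref{kummer}.

\section{The CM points}

\subsection{The base point}
For $\tau_0\in k$ in the upper half plane, define $\iota:k\to M_2(\Q)$ by $\iota(t)\binom{\tau_0}1=\binom{t\tau_0}t$. Put $c_0=3$ if $3\mid d$ and $\nu_3\ne1$, and $c_0=1$ otherwise. Let $\CO_c'=\Z+c\CO_k$, with ring class field $k[c]$, and let
\[\CT=\Bigl\{t\in\prod_{\ell\mid N'}(\CO'_{c_0}\otimes\Z_\ell)^\times:\ \Nm t\equiv1\bmod3\Bigr\}.\]

\begin{proposition}\label{base}
There is $\tau_0$ such that $\fc=\Z\tau_0+\Z$ has order $\CO'_{c_0}$, such that $\Z p\tau_0+\Z=\bar\fp\fc$ for all $p\mid M$, and such that $\iota(\CT)\subset\fU$ and $\rho\circ\iota=\nu$ on $\CT$.
\end{proposition}

\begin{proof}
Any pair of lattices $\fc'\subset\fc$ with cyclic quotient of order $N_0$ is homothetic to a pair $\Z N_0\tau_0+\Z\subset\Z\tau_0+\Z$. Away from $3$ take $\fc=\CO_k$ and $\fc'=\prod\bar\fp$. The upper left entry of $\iota(t)$ is then $t$ modulo each $\bar\fp$. By Lemma \ref{character}, $\rho\circ\iota$ and $\nu$ agree away from $3$.

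If $3\nmid d$, then $\CO_{k,3}=\Z_3[\vartheta]$, with $\vartheta^2=-3$ for $d\equiv1$ and $\vartheta^2=3$ for $d\equiv2\bmod3$. If $c_0=3$, then $\CO'_3\otimes\Z_3=\Z_3[\vartheta]$ with $\vartheta^2=\pm9$. In these cases let $\fc_3$ have basis $(1,\vartheta)$, and if $3\mid N_0$ let $\fc'_3$ have basis $(3,\vartheta)$. The matrix of $1+\vartheta$ is $\sm11{\vartheta^2}1$. By \eqref{rho}, $\rho_3\circ\iota$ is given by an element of $\mathcal X$, which is trivial exactly when $d\equiv2\bmod3$ and $n\equiv7\bmod9$. Since $\alpha$ is odd, Lemma \ref{character} shows that the same is true of $\nu_3$.

If $3\mid d$ and $\nu_3=1$, take $\fc_3=\CO_{k,3}$. If moreover $3\mid N_0$, then oddness forces $d\equiv6\bmod9$. So $3$ splits in $k$, and we take for $\fc'_3$ a prime above $3$. By \eqref{rho}, $\rho_3\circ\iota$ is trivial on $1+3\CO_{k,3}$, hence trivial.

In all cases $\rho_3\circ\iota=\nu_3^{\pm1}$. Multiplying both lattices by an ideal prime to $N'$ of norm $\equiv2\bmod3$ conjugates $\iota$ by a matrix with that determinant. This inverts $\rho_3\circ\iota$ and changes nothing at $M$, so we can arrange the right sign.
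\end{proof}

Let $x_1\in X_1(N)$ be the point $\tau_0$. For each large prime choose a subgroup of that order in the underlying elliptic curve which is not stable under $\CO_k$. For a squarefree product $c$ of large primes, let $x_c$ be the quotient of $x_1$ by the chosen subgroups. Let $H_c$ be the class field of $k$ for the group of $t\in(\CO'_c\otimes\widehat\Z)^\times$ with $t\equiv1\bmod3N'$. It contains $L(\sqrt[3]{\alpha/\beta})$, and all points of level $N'$ above $x_c$ are defined over it. Moreover
\[\Gal(H_c/H_1)=\prod_{\ell\mid c}(\CO_k/\ell)^\times/(\Z/\ell)^\times.\]

\subsection{The auxiliary fields}
Let $T=T_3E$. It is free of rank one over $\CO_3$, and $G_L$ acts on it by a character $\Psi\equiv1\bmod\lambda$. Number the primes dividing $M$ as $p_1,p_2,\dots$, with corresponding $\fp_i$ and $\fP_i$. Let $\Gamma\simeq\Z_3^2$ have basis $\gamma_1,\gamma_2$, and put $\Gamma_j=\Gamma/\Gamma^{3^j}$. Fix $s\in G_k$ which is nontrivial on $K$ and whose image in $\Gal(k^{\rm ab}/k)$ lies in the pro-$2$ part.

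\begin{lemma}\label{aux}
For each $j\ge1$ there are large primes $\ell_1,\ell_2\equiv1\bmod3^{2j}$, split in $k$, and a ring class character $\chi_j:G_k\to\Gamma_j$ of conductor $\ell_1\ell_2$, such that:
\begin{enumerate}
\item at a prime above $\ell_i$, inertia maps onto $\langle\gamma_i\rangle$ and the decomposition group maps onto $\Gamma_j$;
\item $\chi_j$ is trivial at the primes above $3$, and $\chi_j(\fp_i)=\gamma_1\gamma_2^i$;
\item for the primes $v\mid\ell_1\ell_2$ of $L$, the valuation of $\Psi(\Fr_v)-1$ is bounded independently of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the two coordinates of $\chi_j$ in turn. Let $\Sigma$ be a finite set of primes of $k$, stable under conjugation, which generates the class group and contains the primes above $3M$. For the second coordinate let it also contain those above $\ell_1$. Let $a$ be a homomorphism from the ideals supported in $\Sigma$ to $\Z_3$, odd under conjugation, with the values required by (2). For the second coordinate we also require the value $1$ at a prime above $\ell_1$.

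Put $k_\infty=k(\mu_{3^\infty})$. Since $\omega\notin k$, Kummer theory gives $g\in G_{k_\infty}$ acting on the $3$-power roots of the $\Sigma$-units through $a/2$. This Kummer extension meets $k^{\rm ab}$ only in $k_\infty$. So in the second step we may also ask that the first coordinate of $\chi_j$, which is totally ramified at $\ell_1$, take the value $1$ at $g$.

Choose a prime $\fl$ of degree one and norm $\ell$ whose Frobenius is close enough to $g$. Then $\ell\equiv1\bmod3^{2j}$, and a suitable surjection $\log:(\CO_k/\fl)^\times\to\Z/3^j$ equals $a/2$ on the $\Sigma$-units. The formula $\fd\cdot(x)\mapsto a(\fd)+\log(x/\bar x)$, with $\fd$ supported in $\Sigma$, defines the required coordinate. This gives (1) and (2).

For (3), note that $\Psi^3$ is the cube of the character of $E_1$. On $G_{k_\infty}$, conjugation by $G_\Q$ therefore changes it at most to its inverse. So it suffices to keep $\Psi^3(g)$ away from $1$. Choose $g_1\in G_{k_\infty}$ with $\Psi(g_1)$ of infinite order, and $g_2\in G_L$ with cyclotomic character $4$. In the abelianization of $G_{k_\infty}$, the element $g'=g_1^{(s-1)(g_2-4)}$ acts trivially on $k^{\rm ab}$ and on our Kummer extensions, and $\Psi^3(g')=\Psi(g_1)^{18}\ne1$. It is independent of $j$, so one of $g$ and $gg'$ will do.
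\end{proof}

Let $k_j$ be the field cut out by $\chi_j$, and let $\Sigma$ be the set used for the first coordinate, taken independent of $j$. Let $\Omega'_j$ be the Galois closure over $\Q$ of the field generated by $H_1$, $E[3^j]$ and the $3^j$-th roots of the $\Sigma$-units. Put $\Omega_j=\Omega_j'k_j$. By the ramification at $\ell_1\ell_2$, the group $\Gamma_j$ is a direct factor of $\Gal(\Omega_j/L)$.

A \emph{Kolyvagin prime} is a large prime $q$ whose Frobenius in $\Omega_j$ is conjugate to complex conjugation. It is inert in $k$ and $K$, and $q\equiv-1\bmod3^j$ and modulo $N'$. The $\Sigma$-units are $3^j$-th powers modulo $q$. So the formula $\fd\cdot(x)\mapsto\log(x/\bar x)$ defines a cyclic extension $k(q)\subset k[q]$ of $k$ of degree $3^j$, totally ramified at $q$. Let $\sigma_q$ generate its Galois group, and put $\Nm_q=\sum\sigma_q^i$ and $D_q=\sum i\sigma_q^i$, with $0\le i<3^j$. For a squarefree product $m$ of Kolyvagin primes put $k_{j,m}=k_j\prod_{q\mid m}k(q)$ and $D_m=\prod_{q\mid m}D_q$.

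\subsection{The points on \texorpdfstring{$E$}{E}}
Let $\phi:E_\beta\to E$ be the twist $(x,y)\mapsto((\alpha/\beta)^{2/3}x,(\alpha/\beta)y)$. Then $\sigma\phi(P)=[\nu(\sigma)^{-1}]\phi(\sigma P)$ for $\sigma\in G_L$. Let $m$ have $r$ prime factors, put $c=\ell_1\ell_2m$, let $\tau_m$ represent $s^rx_c$, and put
\[Q_m=\phi(\varphi(s^rx_c))\in E(H_c).\]
Up to a diamond operator, $s^rx_c$ comes from $x_1$ by an isogeny of degree prime to $N'$ and $\equiv1\bmod3$. At the primes dividing $N'$, the embedding attached to $\tau_m$ is thus conjugate to $\iota$ under $\fU$. By Propositions \ref{transform} and \ref{base} and Shimura's reciprocity law \cite[Theorem 6.31]{Sh}, the point $e_0Q_m$ is fixed by $\sigma_t$ for all $t\in\CT$.

The group $\Gal(H_c/H_1)$ is generated by inertia groups at primes of good reduction, so it fixes $E(H_c)[e_0]$. Also $3^j$ divides $[H_c:H_1k_{j,m}]$. Hence, for large $j$, the point $Q_m'=\Tr_{H_c/H_1k_{j,m}}Q_m$ is itself fixed by $\CT$. Let $H'\subset H_1$ be the fixed field of $\CT$, and define
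\[P_m=\Tr_{H'k_{j,m}/Lk_{j,m}}Q'_m\in E(Lk_{j,m}),\qquad U_m=\Nm_{k[c_0c]/k_{j,m}}U(\tau_m).\]

\begin{proposition}\label{euler}
\begin{enumerate}
\item If $q\mid m$, then $\Nm_qP_m=0$.
\item If $q\mid m$ and $\fQ$ is a prime of $\bar\Q$ above $q$, there is an $\CO$-linear isomorphism $i_\fQ$ between the groups of points of $E$ modulo $s^{-1}\fQ$ and modulo $\fQ$ such that
\[\red_\fQ(gP_m)=\frac{q+1}{3^j}\,i_\fQ\bigl(\red_{s^{-1}\fQ}(gP_{m/q})\bigr)\qquad(g\in G_L).\]
\item The norm of $\delta(P_m)$ to $k_{j,m}$ is $U_m^{\pm1}$ modulo $k^\times$ and cubes.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the standard relations (cf.\ \cite[Proposition 3.7]{Gr}). The conjugates of $x_c$ over $H_{c/q}$ form the divisor $T_qx_{c/q}$. Modulo any prime above $q$, the point $x_c$ is the image of $x_{c/q}$ under the $q$-power Frobenius $\mathrm F$. No diamond operator appears, as $q\equiv-1\bmod N$.

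Since $a_q=0$ and $T_q\infty=(q+1)\infty$, we get (1).

Both $\mathrm F$ and $s$ exchange $\varphi$ with its conjugate over $\Q$. So $i_\fQ=\phi\,\mathrm F\,s\,\phi^{-1}$ is $\CO$-linear, and it sends $\red_{s^{-1}\fQ}(gQ_{m/q})$ to $\red_\fQ(gQ_m)$. The sum defining $P_m$ has $(q+1)/3^j$ terms above each term of the sum defining $P_{m/q}$. This gives (2).

Put $A=\Nm_{H_c/H_1k_{j,m}}U(\tau_m)$. It lies in $H'k_{j,m}$, since $\CT$ fixes $k[c_0c]$. By \eqref{kummer}, $\delta(Q_m')A$ becomes a cube in $H_1k_{j,m}$. By Kummer theory its class comes from $H'^\times$. The norm of $A$ to $k_{j,m}$ is $U_m$ to the exponent $[H_c:H_1][H':k]/[k[c_0c]:k]$, which is a power of $2$. This gives (3).
\end{proof}

\section{The Kolyvagin classes}

\subsection{The limit over \texorpdfstring{$j$}{j}}
Put $\Lambda=\CO_3[[\Gamma]]$ and $\Lambda_0=\Lambda/\lambda=\F_3[[\Gamma]]$. These are regular local rings of dimensions $3$ and $2$. Let $\fm$ be the maximal ideal of $\Lambda$ and $I$ its augmentation ideal.

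Fix a nonprincipal ultrafilter on the set of indices $j$. From now on $\ell_1$, $\ell_2$ and the Kolyvagin primes are sequences of primes indexed by $j$. A finite $\Lambda$-module $A$ is a Galois module through $\chi_j$ for large $j$. Let $H^i_m(A)$ be the ultraproduct of the cohomology groups of $T\otimes_{\CO_3}A$ for the maximal extension of $L$ unramified outside $3M\ell_1\ell_2m$. These groups have bounded order, so $H^i_m(A)$ is finite. For finitely generated $A$ put $H^i_m(A)=\varprojlim_aH^i_m(A/\fm^aA)$. Local cohomology groups are defined in the same way.

This is the patched cohomology of \cite{Sw}. Ultraproducts and inverse limits of finite groups are exact. So these are finitely generated $\Lambda$-modules, and the long exact sequences, the Euler characteristic formulas and local and global duality hold as for ordinary $3$-adic representations.

Inertia at $\ell_i$ and at $\fP$ shows that $H^0_m(A)\subset A[\fm]$. If $\Theta$ is a prime element of $\Lambda$ and $a\notin(\Theta)$, then $\Lambda/(\Theta,a)$ has no $\fm$-torsion. Hence
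\begin{equation}\label{tf}
H^1_m(\Lambda/\Theta)\text{ is torsion-free over }\Lambda/\Theta.
\end{equation}

Let $q$ be a Kolyvagin prime and $\fQ$ a prime above it. The decomposition group of $\fQ$ in $G_L$ acts trivially on $T\otimes A$. So a local class is determined by its values at an inertia element $\sigma_\fQ$ lifting $\sigma_q$ and at a Frobenius element $\Fr_\fQ$ trivial on $k(q)$. It is \emph{unramified} if the first value vanishes, and \emph{transverse} if the second does. The transverse condition is its own annihilator.

\subsection{The classes}
We follow \cite{Mc}. Let $G_m=\Gal(k_{j,m}/k_j)$. The ring $\Z[G_m]/(\Nm_q:q\mid m)$ is torsion-free, and $(\sigma_q-1)D_q=3^j$ in it. So for $\sigma\in G_{Lk_j}$ it has a unique element $b_\sigma$ with $(\sigma-1)D_m=3^jb_\sigma$. By Proposition \ref{euler}(1), the formula
\[\sigma\longmapsto(\sigma-1)\bigl(3^{-j}D_mP_m\bigr)-b_\sigma P_m\]
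defines a class in $H^1(Lk_j,E[3^j])$, whose restriction to $Lk_{j,m}$ is the Kummer class of $D_mP_m$. By Shapiro's lemma, normalized so that $\Gamma$ acts by the Galois action, these classes define $\kappa_m\in H^1_m(\Lambda)$.

\begin{proposition}\label{local}
\begin{enumerate}
\item For $v\mid3$, the class $\kappa_m$ has image zero in the free $\Lambda$-module $\bigl(H^1(L_v,T)/E(L_v)\widehat\otimes\Z_3\bigr)\otimes\Lambda$.
\item For $\fQ\mid q\mid m$, the class $\kappa_m$ is transverse at $\fQ$, and $\kappa_m(\sigma_\fQ)$ equals $\kappa_{m/q}(\Fr_{s^{-1}\fQ})$ up to a unit of $\CO_3$.
\end{enumerate}
\end{proposition}

\begin{proof}
The primes above $3$ split completely in $Lk_j/L$ and are unramified in $Lk_{j,m}/L$. So the image of our class in $H^1(L_v,E)$ is unramified, and is killed by the order of the component group. The module in (1) is free, because $H^1(L_v,T)/E(L_v)\widehat\otimes\Z_3$ is the Tate module of $H^1(L_v,E)$. This proves (1).

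Modulo $\fQ$, the operator $D_q$ acts as $3^j(3^j-1)/2$. So every conjugate of $D_mP_m$ is divisible by $3^j$ in the completion of $Lk_{j,m}$, which is transversality. The value of the cocycle at $\sigma_\fQ$ reduces to $-\red_\fQ(D_{m/q}P_m)$. The curve $E$ has supersingular reduction over $\F_q$, so its $q^2$-power Frobenius is $-q$. Hence the value at $\Fr_{s^{-1}\fQ}$ of the cocycle for $m/q$ reduces to $-3^{-j}(q+1)\red_{s^{-1}\fQ}(D_{m/q}P_{m/q})$. The same holds for the $\Gamma_j$-conjugates, and (2) follows from Proposition \ref{euler}(2).
\end{proof}

\subsection{Selmer groups in characteristic \texorpdfstring{$3$}{3}}
Let $\theta$ be a prime element of $\Lambda_0$, and let $\F$ be the fraction field of $\Lambda_0/\theta$. The limit $\chi$ of the $\chi_j$ has $\chi^2\ne1$ in $\F$. Identify $T/\lambda T$ with the trivial module $\F_3$, and put
\[H(\chi)=\varinjlim_mH^1_m(\Lambda_0/\theta)\otimes\F.\]
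Define $H(\chi^{-1})$ in the same way with the inverse character. Since $\chi_j(s)=1$, conjugation by $s$ gives an involution of each space. Its $+1$ and $-1$ eigenspaces are the cohomology over $k$ of $\F(\chi^{\pm1})$ and of its twist by $\mu_3$. Complex conjugation gives $\F$-linear maps $z\mapsto z^*$ which exchange the two spaces and commute with $s$.

By Lemma \ref{aux}(1), the local cohomology of $\F(\chi^{\pm1})$ vanishes above $\ell_1\ell_2$. For local conditions $\mathcal L_v$ over $L$ or over $k$, global duality gives
\begin{equation}\label{GW}
\dim\Sel_{\mathcal L}-\dim\Sel_{\mathcal L^\perp}=\sum_v\bigl(\dim\mathcal L_v-\dim H^0_v\bigr),
\end{equation}
where each complex place contributes $-1$.

Let $Y_0(m)\subset H(\chi)$ consist of the classes which come from units above $3$, are transverse above $m$ and are unramified elsewhere. The dual group $Z_0(m)\subset H(\chi^{-1})$ consists of the classes transverse above $m$ and unramified elsewhere. For each eigenspace of $s$, the primes of $k$ above $3$ contribute $2$ to \eqref{GW}. Therefore
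\begin{equation}\label{rankone}
\dim Y_0(m)^\pm=1+\dim Z_0(m)^\mp.
\end{equation}

Since $\crk(\alpha)=1$, the Bloch--Kato Selmer group of $V=T\otimes\Q$ over $L$ is a line over $\Q_3(\omega)$. Let $z_0\in H^1(L,T)$ span it. Call a Kolyvagin prime $q$ \emph{good} if $z_0(\Fr_\fQ)\ne0$ in $T$ for some $\fQ\mid q$.

\begin{lemma}\label{cheb}
Let $\Phi$ be a nonzero element of the symmetric algebra of a finite-dimensional subspace $H\subset H(\chi)$. There are infinitely many good primes $q$ having a prime $\fQ\mid q$ such that the evaluation $y\mapsto y(\Fr_\fQ)$ does not kill $\Phi$, and $y^*(\Fr_\fQ)=y(\Fr_\fQ)$ for all $y\in H$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the ultraproduct of the groups $G_{\Omega_j}$. For $h\in\mathcal G$ let $\bar h$ be its conjugate by complex conjugation. By Chebotarev's theorem for each $j$, there are Kolyvagin primes whose Frobenius over $\Q$ approximates complex conjugation times $h$. For them $y(\Fr_\fQ)=y(h)+y(\bar h)=y^*(\Fr_\fQ)$ for $y\in H$, and $z_0(\Fr_\fQ)=z_0(h)+z_0(\bar h)$.

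Restriction to $\mathcal G$ is injective on $H$, because $\Gamma_j$ is central in $\Gal(\Omega_j/L)$ and $\chi\ne1$. The homomorphisms $y(h)$ and $y(\bar h)$ are equivariant for the distinct characters $\chi$ and $\chi^{-1}$. So the linear forms $y\mapsto y(h)+y(\bar h)$ span the dual of $H$. They form an additive group stable under the scalars $\chi(g)+\chi(g)^{-1}$, which generate an infinite ring. This group is therefore Zariski dense, and some $h$ does not kill $\Phi$.

Put $\Omega'=\bigcup\Omega'_j$. The abelian normal subgroup $\Gal(\Omega'/k_\infty)$ of $\Gal(\Omega'/L)$ acts nontrivially on $V$. Hence $H^1(\Gal(\Omega'/L),V)=0$, and $z_0$ is nonzero on $G_{\Omega'}$. As $\Psi\ne\bar\Psi$, some $h_0\in G_{\Omega'}$ has $z_0(h_0)+z_0(\bar h_0)\ne0$. After multiplying by inertia elements above $\ell_1\ell_2$, we may take $h_0\in\mathcal G$. Then $h$ and $hh_0^3$ give the same linear form on $H$, and one of them gives good primes.
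\end{proof}

\section{Elliptic units}

Let $G=\Gal(k_{j,m}/k)=\Gamma_j\times G_m$. Let $S$ consist of the infinite place of $k$ and the primes above $c=\ell_1\ell_2m$. For the field $k_{j,m}$, let $C_j$ be the $S$-class group, $\mathcal E_j$ the group of $S$-units, and $X_j$ the group of divisors of degree zero supported above $S$, all tensored with $\Z_3$. The Stark element $\varepsilon$ is the unit, a priori with real exponents, such that
\[L_S'(0,\psi)=-\sum_{g\in G}\psi(g)\log|g\varepsilon|^2\]
for all characters $\psi$ of $G$. We use the following result.

\begin{theorem}[Bullach--Hofer; Burns--Kurihara--Sano]\label{etnc}
The element $\varepsilon$ lies in $\mathcal E_j$, and there is an exact sequence $0\to C_j\to\mathcal S_j\to X_j\to0$ of $\Z_3[G]$-modules such that
\[\Fitt^1(\mathcal S_j)=\{\mathsf f(\varepsilon):\mathsf f\in\Hom_{\Z_3[G]}(\mathcal E_j,\Z_3[G])\}.\]
\end{theorem}

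Indeed, \cite[Theorem B]{BH} proves the $3$-part of the equivariant Tamagawa number conjecture for abelian $3$-extensions of an imaginary quadratic field, whether or not $3$ splits. (The cyclotomic $\mu$-invariant of such an extension vanishes, by Ferrero--Washington and Iwasawa.) That conjecture implies the formula by \cite[Theorem 1.5(ii)]{BKS}, whose proof works one prime at a time. For the auxiliary set of places in \cite{BKS} we take one large prime of norm $\equiv2\bmod3$, which has no effect after tensoring with $\Z_3$.

Let $\kappa_m^0\in H^1_m(\Lambda_0)$ be the reduction of $\kappa_m$. Put $\theta_i=1-\gamma_1\gamma_2^i$, for the indices $i$ of the primes $p_i$. These are pairwise nonassociate prime elements of $\Lambda_0$.

\begin{proposition}\label{primitive}
For each prime element $\theta$ of $\Lambda_0$ there are a product $m$ of good primes and a $\Lambda_0$-linear map $\mathsf f:H^1_m(\Lambda_0)\to\Lambda_0$ such that $\mathsf f(\kappa_m^0)=b\prod_i\theta_i$ with $\theta\nmid b$.
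\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $m$.} Suppose that $0\ne z\in Z_0(m)^+$. By \eqref{rankone} there is $0\ne y\in Y_0(m)^-$. Lemma \ref{cheb}, applied to $y\cdot z^*$, gives a good prime $q$ at which $y$ and $z$ are unramified and nonzero. The reciprocity law over $k$, applied to $y$ and any $z'\in Z_0(mq)^+$, shows that $z'$ is unramified at $q$. Being transverse, $z'$ vanishes at $q$. So $Z_0(mq)^+\subsetneq Z_0(m)^+$. Starting from $m=1$, we reach an $m$ with $Z_0(m)^+=0$, and we fix it.

\emph{Step 2: the Fitting ideal.} Let $C$ be the inverse limit over $a$ of the ultraproducts of the modules $C_j\otimes_{\Z_3[G]}\Lambda_0/\fm^a$, where $G_m$ acts trivially on $\Lambda_0$. By inflation--restriction the $C_j$ need boundedly many generators, so $C$ is finitely generated.

We claim that $C$ vanishes at $(\theta)$. Otherwise there is a nonzero map $C\to\Lambda_0/\theta$. For $A=\Lambda_0/(\theta,\fm^a)$, class field theory turns it into a $G$-invariant class in $H^1(k_{j,m},A)$, unramified everywhere and trivial above $m$. Choose $\gamma\in\Gamma$ with $\theta\nmid\gamma-1$. As $\gamma-1$ kills $H^2(G,A)$, its product with this class comes from $H^1(k,A)$. Any preimage is unramified outside $S$ and transverse above $m$. By compactness we get a nonzero element of $(Z_0(m)^+)^*$, contrary to Step 1.

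Fitting ideals commute with base change. So there are elements of $\Fitt^0(C_j)$ whose images in $\F_3[\Gamma_j]$ converge along the ultrafilter to an element prime to $\theta$.

The infinite place splits completely, so $X_j=\Z_3[G]\oplus X_j'$, where
\[0\longrightarrow X_j''\longrightarrow X_j'\longrightarrow\bigoplus_{q\mid m}\Z_3[G]/(\sigma_q-1)\longrightarrow0\]
and $X_j''$ is the part supported above $\ell_1\ell_2$. By Lemma \ref{aux}(1), each of the four decomposition groups at these primes contains an element $g_v$ with image $\gamma$ in $\Gamma_j$. The module $X_j''$ has boundedly many generators and is killed by $\prod(g_v-1)$. So a fixed power of this product lies in $\Fitt^0(X_j'')$. The Fitting ideal of an extension contains the product of those of its terms. Theorem \ref{etnc} therefore gives maps $\mathsf f_j$ with
\begin{equation}\label{functional}
\mathsf f_j(\varepsilon)=b_j\prod_{q\mid m}(\sigma_q-1),
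\end{equation}
where the images of the $b_j$ in $\F_3[\Gamma_j]$ converge to an element prime to $\theta$.

\emph{Step 3: the limit formula.} For a lattice homothetic to $\Z\tau+\Z$, let $l$ denote $\log(\operatorname{Im}(\tau)^{1/2}|\eta(\tau)|^2)$. For a character $\psi$ of $G$ of conductor $c$, Kronecker's limit formula says that $L_S'(0,\psi)=-\sum\psi(\fd)l(\fd)$, where $\fd$ runs over the ideal classes of $\CO_c'$.

Put $\fd=\Z\tau_m+\Z$ and $\fd'=3\Z\tau_m+\Z$. Up to a constant, $\log|U(\tau_m)|^2$ is $8$ times the alternating sum of $l$ over the lattices $\prod_{p\mid e}\bar\fp\cdot\fd$ with $e\mid M$, plus the same expression for $\fd'$ if $n\equiv7\bmod9$. If $c_0=1$, all these lattices have conductor $c$. If $c_0=3$, then $\fd'$, when it occurs, has conductor $c$. The conjugates of $\fd$ over $k[c]$ are then the $4$ or $2$ sublattices of index $3$ in $\CO_c'\fd$ which are not $\CO'_c$-stable. The sum of $l$ over all four sublattices of index $3$ in a lattice is $4l$ plus a constant.

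In each case we obtain $a\in\Z[G]$, with augmentation a power of $2$, such that $U_m$ and $\varepsilon^{a\prod(1-\Fr_{\fp_i})}$ have the same logarithmic $\psi$-components for every $\psi$ of conductor $c$. The other characters are killed by
\[\Delta=(\gamma_1-1)(\gamma_2-1)\prod_{q\mid m}(\sigma_q-1).\]
The number $U(\tau_m)^3$ is a product of quotients of discriminants of lattices that differ by a factor $\bar\fp$. So it generates an ideal coming from $k$, and $U_m^\Delta$ is a unit. It follows that $\Delta$ kills $U_m/\varepsilon^{a\prod(1-\Fr_{\fp_i})}$ in $k_{j,m}^\times\otimes\Z_3$.

\emph{Step 4: the derivative.} The ring $\F_3[G]$ is self-injective, so the reduction of $\mathsf f_j$ extends to a $G$-linear map $k_{j,m}^\times/3\to\F_3[G]$. The annihilator of $\Delta$ in $\F_3[G]$ is generated by the $(3^j-1)$-th powers of its factors. Modulo $3$ we have $D_q(\sigma_q-1)=-\Nm_q$ and $D_q(\sigma_q-1)^2=0$. So \eqref{functional} gives
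\[\mathsf f_j(U_m^{D_m})\equiv\pm\,a\,b_j\prod_i\theta_i\prod_{q\mid m}\Nm_q\pmod{(\gamma_1-1)^{3^j-1},\ (\gamma_2-1)^{3^j-1}}.\]

Compose $\mathsf f_j$ with the norm $(Lk_j)^\times/3\to k_j^\times/3$ and with the natural map to $k_{j,m}^\times/3$. The result takes values in $\F_3[G]^{G_m}\simeq\F_3[\Gamma_j]$. The same construction applies to the subfields of $k_j$, compatibly with norms. By Kummer theory and Shapiro's lemma, these maps define in the limit a $\Lambda_0$-linear map $\mathsf f:H^1_m(\Lambda_0)\to\Lambda_0$. By Proposition \ref{euler}(3), the class defining $\kappa_m^0$ maps to $U_m^{\pm D_m}$ times an element of $k^\times$. The latter contributes a $G$-invariant element of $\F_3[G]$, which vanishes in the limit. The limit of $a$ is a unit, and the proposition follows.
\end{proof}

\section{Nontriviality of the CM points}

\begin{proposition}\label{divisor}
Suppose that the image of $\kappa_1$ in $H^1_1(\Lambda/I)$ is torsion. Then there is a prime element $\Theta\in I$ such that $\kappa_m\in\Theta H^1_m(\Lambda)$ for every product $m$ of good primes.
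\end{proposition}

\begin{proof}
Let $q$ be good, with $z_0(\Fr_\fQ)\ne0$. For a finitely generated $\Lambda$-module $A$, let $\mathcal R(A)$ be the set of classes in the localization $H^1_1(A)_I$ which vanish at $\fQ$ and map to zero in $(H^1(L_v,V)/H^1_f(L_v,V))\otimes A_I$ for all $v\mid3$. The functor $\mathcal R$ is left exact, because $H^0_1(A)_I=0$ and the local targets are exact in $A$.

We claim that $\mathcal R(A)=0$. The local cohomology of $T$ is finite above $M$, and it is finite above $\ell_1\ell_2$ by Lemma \ref{aux}(3). So $\mathcal R(\Lambda/I)$ lies in the line spanned by $z_0$, and is zero. In general we use induction on the dimension of $A$. By d\'evissage we may take $A=\Lambda/J$ for a prime ideal $J\subsetneq I$. For $a\in I\setminus J$ we have $\mathcal R(A)/a\subset\mathcal R(A/a)=0$, and Nakayama's lemma proves the claim.

Fix one good prime and such a $\fQ$. By hypothesis $\kappa_1(\Fr_\fQ)\in T\otimes\Lambda\simeq\Lambda$ lies in $I$. So it is divisible by a prime element $\Theta\in I$. The image of $\kappa_1$ lies in $\mathcal R(\Lambda/\Theta)=0$, and by \eqref{tf} it vanishes in $H^1_1(\Lambda/\Theta)$. Thus $\Theta$ divides $\kappa_1$.

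Now let $m>1$, and suppose that $\Theta$ divides $\kappa_{m/q}$ for all $q\mid m$. By Proposition \ref{local}(2), the image of $\kappa_m$ modulo $\Theta$ is locally trivial at every prime above $m$. It therefore lies in $H^1_1(\Lambda/\Theta)$, and in $\mathcal R(\Lambda/\Theta)$ formed with any $q\mid m$. As before it is zero.
\end{proof}

\begin{theorem}\label{nontorsion}
The image of $\kappa_1$ in $H^1_1(\Lambda/I)$ is not torsion.
\end{theorem}

\begin{proof}
Suppose it is, and write $\kappa_m=\Theta\kappa_m'$ as in Proposition \ref{divisor}. The image of $\Theta$ in $\Lambda_0$ is a nonzero nonunit. Let $\theta$ be a prime factor of it. By \eqref{tf} there is a unique $y_m\in H^1_m(\Lambda_0)$ with $\kappa_m^0=\theta y_m$, and it is a multiple of the reduction of $\kappa'_m$. By Proposition \ref{primitive}, $\theta$ must be associate to some $\theta_i$, and there is an $m$ with $\theta\nmid\mathsf f(y_m)$. Fix this $m$. The image $y$ of $y_m$ in $H(\chi)$ is nonzero.

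Put $\fP=\fP_i$. For every product $m'$ of good primes, the class $y_{m'}$ has the following properties.
\begin{itemize}
\item It satisfies the conditions $W_v$ above $3$, and it is transverse above $m'$. This follows from Proposition \ref{local}, since the modules in which these conditions are tested are torsion-free.
\item It is unramified above $M$, since Frobenius has no invariants on $\Lambda_0$.
\item It is locally trivial at $\fP$ and $\bar\fP$. Indeed, inertia there acts on $T\otimes\Lambda$ through $\omega$. Its $H^0$ is zero, and its $H^1$ is $\Lambda_0$, on which Frobenius has no invariants. So the local $H^1$ of $T\otimes\Lambda$ vanishes.
\end{itemize}

Let $Y\subset H(\chi)$ be the Selmer group with the conditions $W_v$ above $3$, zero at $\fP$ and $\bar\fP$, transverse above $m$ and unramified elsewhere. Its dual $Z\subset H(\chi^{-1})$ has the same conditions, except that there is none at $\fP$ and $\bar\fP$. In \eqref{GW}, the primes above $3$ contribute $2$ and the infinite places contribute $-2$. As $\chi(\fp_i)=1$ in $\F$, the primes $\fP$ and $\bar\fP$ contribute $-2$. Since $0\ne y\in Y$, we get
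\begin{equation}\label{three}
\dim Z=\dim Y+2\ge3.
\end{equation}

Let $z\in Z$, and let $q\nmid m$ be good. In the reciprocity law for $y_{mq}$ and $z$, only the two primes of $L$ above $q$ contribute. They lie below $\fQ$ and $s\fQ$. Dividing the relation of Proposition \ref{local}(2) by $\theta$, we obtain
\[(sy)(\Fr_\fQ)\,z(\Fr_\fQ)=\pm\,y(\Fr_\fQ)\,(sz)(\Fr_\fQ).\]
By Lemma \ref{cheb}, $(sy\cdot z^*)^2=(y\cdot sz^*)^2$ in the symmetric algebra of $H(\chi)$. Hence
\[sy\cdot z^*=\pm\,y\cdot sz^*.\]

If $y$ and $sy$ are linearly independent, then by unique factorization every $z^*$ is a multiple of $y$. This contradicts \eqref{three}.

If $sy=\pm y$, then every $z\in Z$ satisfies $sz=\pm z$. So $Z$ lies in a single eigenspace of $s$, say with sign $\epsilon$. Its elements are unramified at $s\fP$ and $s\bar\fP$, hence also at $\fP$ and $\bar\fP$. Therefore $Z^*\subset Y_0(m)^\epsilon$. By \eqref{three} and \eqref{rankone}, $Z_0(m)^{-\epsilon}\ne0$. But $W_v$ is self-dual and consists of units, so it contains the unramified classes. Thus $Z_0(m)\subset Z$, and $Z$ meets the other eigenspace of $s$. This is again a contradiction.
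\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The image of $\kappa_1$ in $H^1_1(\Lambda/I)$ is the limit of the Kummer classes of the points $R_j=\Tr_{Lk_j/L}P_1\in E(L)$. By Theorem \ref{nontorsion}, some $R_j$ has infinite order. Since $E(L)\otimes\Q=E(F)\otimes K$, the group $E(F)$ is infinite. Its rank is at most $\crk(\alpha)=1$. So the rank is one, the $3$-primary part of the Tate--Shafarevich group is finite, and $X^3+Y^3=\alpha$ has infinitely many solutions in $F$.

A nonzero multiple of $R_j$ is the image under $\phi$ of $\sum_{\sigma\in\Gal(H_c/L)}[\nu(\sigma)^{-1}]\varphi(\sigma x_c)$, where $c=\ell_1\ell_2$. So a Heegner point attached to the abelian surface of $f$ and to the character $\nu$ has infinite order. By the Gross--Zagier formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ}, the corresponding Rankin--Selberg $L$-function has a simple zero at the centre. Its Galois representation over $k$ is induced from $V$. It is therefore the $L$-function of the Hecke character of $E/L$, which is $L(E/F,s)$.
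\end{proof}

\section{Examples}

(1) For $n=7$ we have $u=\eta(\tau)\eta(3\tau)/\eta(7\tau)\eta(21\tau)$, and
\[-u=-\sq^{-3}+1+\sq^3+\sq^6-\sq^9-2\sq^{12}+\sq^{15}-3\sq^{18}+\cdots.\]
These are the first terms of the descent function computed in \cite[\S10]{Yin}, in agreement with Theorem \ref{cubic}.

(2) Let $d=2$. Then $3$ is inert, and $k=\Q(\sqrt{-6})$ has class number $2$. The element $\pi=2\sqrt2-1$ has norm $-7$. Since $\pi^4=113-72\sqrt2\equiv-4\bmod9$, it is rational at $3$, hence odd. Indeed $\pi=(\sqrt2)^3+(-1)^3$.

(3) Let $d=3$. Then $3$ is ramified and $k=\Q(i)$. Every element of $\Z[\sqrt3]$ of absolute norm a prime $p\equiv4\bmod9$ is a cube sum. For two associates of norm $13$ we have
\[11+6\sqrt3=(1+\sqrt3)^3+1^3,\qquad5-2\sqrt3=\Bigl(\frac2{\sqrt3}\Bigr)^3+\Bigl(\frac{\sqrt3-2}{\sqrt3}\Bigr)^3.\]

(4) Let $d=6$, so that $k=\Q(\sqrt{-2})$. Here the statement is the same as over $\Q$: if $\pi\in\Z[\sqrt6]$ has absolute norm a prime $p\equiv4,7\bmod9$, then both $\pi$ and $\pi^2$ are cube sums. For $p=139$ we have $25+9\sqrt6=(2+\sqrt6)^3+(-1-\sqrt6)^3$.

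\end{document}
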